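\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Lacunary maximal functions over $\ell^q$ balls]{A dimension-free weak type $(1,1)$ estimate for lacunary maximal functions over $\ell^q$ balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

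\begin{abstract}
Let $1\le q<\infty$. We prove that the dyadic Hardy--Littlewood maximal operator over the $\ell^q$ balls in $\R^d$ is of weak type $(1,1)$ with a constant independent of $d$ if and only if $q\le2$. For $q\le 2$, and in particular for the cross-polytope, the estimate holds along every lacunary set of radii. For $q>2$ it fails along every infinite set of radii, however sparse.
\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be the unit ball of the $\ell^q$ norm $|\cdot|_q$ on $\R^d$. For $t>0$ and a set of radii $\T\subset(0,\infty)$ put
\[
A_tf(x)=\frac1{|B|}\int_Bf(x-ty)\,dy,\qquad M_\T f(x)=\sup_{t\in\T}A_t|f|(x).
\]
We denote by $C(q,d,\T)$ the best constant in the weak type $(1,1)$ inequality
\begin{equation}\label{eq:weak}
\lambda\,|\{M_\T f>\lambda\}|\le C(q,d,\T)\,\|f\|_{L^1(\R^d)},\qquad \lambda>0.
\end{equation}
Given $\rho>1$, we call $\T$ \emph{$\rho$-lacunary} if $t'\ge\rho t$ whenever $t<t'$ belong to $\T$. The basic example is the dyadic set $\{2^k:k\in\Z\}$.

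On $L^p$ with $p>1$ these operators are bounded uniformly in $d$. For dyadic radii Bourgain \cite{B1} and Carbery \cite{Ca} proved this for every symmetric convex body. For $\T=(0,\infty)$ it is due to Stein when $q=2$ (see \cite{SS}), to M\"uller \cite{Mu} when $q<\infty$, and to Bourgain \cite{B2} when $q=\infty$. Mirek, Niksi\'nski, Szarek and Wr\'obel \cite{MNSW} recently treated all unconditional bodies.

The question whether such uniformity survives at $p=1$ goes back to Stein and Str\"omberg \cite{SS}. They obtained the bound $O(d\log d)$ for all symmetric convex bodies. For lacunary radii this improves to $O(\log d)$, see Men\'arguez and Soria \cite{MS} and Naor and Tao \cite{NT}. More is known for two values of $q$. For cubes and $\T=(0,\infty)$ Aldaz \cite{Al} showed that the constants are unbounded, and rates of growth were given in \cite{Au,IS}. For Euclidean balls the bound $O(d)$ of \cite{SS} was lowered to $O(\sqrt d\log d)$ by Spector and Stockdale \cite{SpSt}. Wang, Yu, Zhang, Zhang and Zhao \cite{W} then obtained $O(\log\log d)$ and, in another version of the same preprint, a dimension-free bound.

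For a fixed finite $q\ne2$ we know of no published result that decides whether $C(q,d,\T)$ is bounded in $d$, even for dyadic radii. We settle the lacunary problem for all these $q$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $1\le q\le2$. There is a constant $C_q$ such that for every $\rho$-lacunary set $\T$ and every dimension $d$,
\[
C(q,d,\T)\le C_q\Big(1+\frac1{\log\rho}\Big).
\]
\end{theorem}

\begin{remark}
The new range is $1\le q<2$. We include $q=2$ because it needs no separate argument. Nothing from \cite{W} is used.
\end{remark}

For $N$ radii the union bound gives $C(q,d,\T)\le N$. When $q>2$ this is almost optimal in high dimensions, whatever the radii are.

\begin{theorem}\label{thm:lower}
Let $2<q<\infty$ and let $\T$ contain at least $N\ge3$ radii. Then
\[
\liminf_{d\to\infty}C(q,d,\T)\ge c\,\frac{N}{\sqrt{\log N}},
\]
where $c>0$ is an absolute constant.
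\end{theorem}

\begin{corollary}
Let $1\le q<\infty$ and let $\T$ be an infinite lacunary set. Then $\sup_dC(q,d,\T)<\infty$ if and only if $q\le2$.
\end{corollary}

\begin{remark}
Our arguments do not decide the case $\T=(0,\infty)$ for $1\le q<2$, or the dyadic case for $q=\infty$.
\end{remark}

Let us outline the proofs. As in \cite{SZ}, we view the ball as the product density $e^{-|x|_q^q}$ conditioned on the value of $|x|_q^q$, which we carry as an extra variable. Theorem~\ref{thm:main} rests on factoring the one-dimensional average at a large scale through the average at a much smaller scale (Lemma~\ref{lem:fact}). Factorization by division of symbols was used for dimension-free estimates of Riesz transforms in \cite{KW}. Here it is possible because the Fourier transform of $e^{-|u|^q}$ has no real zeros when $q\le2$.

The resulting factor need not be positive, so its tensor powers may have exponentially large norm on $L^1$. We therefore pass to logarithms. In Proposition~\ref{prop:step} the gain in Jensen's inequality absorbs the signed part of the factor. The outcome telescopes when the radius is changed one coordinate at a time, much as comparisons of noisy channels do in information theory \cite{KM}. A stopping argument and a square function estimate on $L^2$, of the kind used in \cite{B1,Ca}, finish the proof.

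For $q>2$ the Fourier transform does vanish. Its zeros let us build a Riesz product whose averages at $N$ given radii are asymptotically independent. Theorem~\ref{thm:lower} then follows from the central limit theorem, which also underlies the lower bounds in \cite{Al,Au}.

\section{Notation and Preliminaries}

The implicit constants in $\lesssim$, $\asymp$ and the letters $c,C$ depend only on $q$. We write $\jb t=1+|t|$, $\Delta_yg(x)=g(x-y)-g(x)$, and $\widehat g(\xi)=\int g(x)e^{-ix\cdot\xi}dx$. Dilating $B$ does not change $C(q,d,\T)$, so from now on
\[
B=\{x\in\R^d:|x|_q^q\le d/q\}.
\]

Let $w(u)=c_qe^{-|u|^q}$ be normalized to have integral one. Put $w_t(u)=t^{-1}w(u/t)$ and $\varphi=\widehat w$, and let $U$ be a random variable with density $w$. For $q\le2$, Bernstein's theorem shows that $w$ is a mixture of centered Gaussians. Since $w$ also has finite variance,
\begin{equation}\label{eq:real}
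0<\varphi(\xi)\le1,\qquad 1-\varphi(\xi)\asymp\min(1,\xi^2)\qquad(\xi\in\R,\ q\le2).
\end{equation}
For $q=1$ we have $\varphi(\zeta)=(1+\zeta^2)^{-1}$. For $q>1$ the function $\varphi$ is even and entire, and has the following classical expansion.

\begin{lemma}\label{lem:asymp}
Let $q>1$ and $\kappa_q=2c_q\Gamma(1+q)\sin(\pi q/2)$. For $|\arg\zeta|\le\pi/(8q)$,
\[
\varphi(\zeta)=\kappa_q\zeta^{-1-q}+O(|\zeta|^{-1-2q}).
\]
\end{lemma}

\begin{proof}
Write $\varphi(\zeta)=c_q\sum_\pm\int_0^\infty e^{\pm i\zeta u-u^q}du$ and rotate the contours to the rays $\arg u=\pm\pi/(4q)$. There $|e^{\pm i\zeta u}|\le e^{-c|\zeta||u|}$ and $|e^{-u^q}-1+u^q|\le|u|^{2q}$. The integrals of $e^{\pm i\zeta u}u^\alpha$ over the two rays add up to $-2\Gamma(1+\alpha)\sin(\pi\alpha/2)\zeta^{-1-\alpha}$. Apply this with $\alpha=0$ and $\alpha=q$.
\end{proof}

Let $\eta$ be the convolution of $(1+s^2)^{-1}$ with the Fej\'er kernel on $\R$, normalized so that $\int\eta=1$. It is positive, bounded and continuous, and
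\begin{equation}\label{eq:eta}
\operatorname{supp}\widehat\eta\subset[-1,1],\qquad \jb t^{-2}\le\frac{\eta(s-t)}{\eta(s)}\le\jb t^2 .
\end{equation}
Indeed, the ratio bound holds for $(1+s^2)^{-1}$ and is preserved by convolution with a positive measure.

Finally, set $\theta(\alpha)=\min(|\alpha|,\alpha^2)$ and $\Theta(\alpha)=e^\alpha-1-\alpha$. We shall use the elementary inequalities
\begin{gather}
\theta\le3\Theta,\qquad \theta\Big(\sum_{l=1}^j\alpha_l\Big)\le j^2\sum_{l=1}^j\theta(\alpha_l),\qquad |\alpha|\min(1,|\beta|)\le\theta(\alpha)+\theta(\beta),\label{eq:el1}\\
(e^\alpha-1)^2\lesssim(1+e^\alpha)\Theta(\alpha),\qquad \Theta(\alpha+\beta)\lesssim e^{|\beta|}\big(\Theta(\alpha)+\theta(\beta)\big).\label{eq:el2}
\end{gather}
The last one follows from \eqref{eq:el1} and $\Theta(\alpha+\beta)=e^\beta\Theta(\alpha)+\Theta(\beta)+\alpha(e^\beta-1)$.

\section{A factorization of the averages and one-dimensional estimates}

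Throughout this section $1\le q\le2$. Fix a small $a=a(q)\in(0,1/8]$ and let
\[
\Omega=\{\zeta\in\mathbb C:|\Im\zeta|\le2a(1+|\Re\zeta|)\}.
\]
Put $q_*=q$ for $q>1$ and $q_*=2$ for $q=1$, so that $1<q_*\le1+q$. If $q<2$, then \eqref{eq:real} and Lemma~\ref{lem:asymp} (or the explicit formula for $q=1$, with $\kappa_1=1$) allow us to choose $a$ so that
\begin{equation}\label{eq:Omega}
\begin{aligned}
|\varphi(\zeta)|&\asymp\jb\zeta^{-1-q}&&\text{for }\zeta\in\Omega,\\
\varphi(\zeta)&=\kappa_q\zeta^{-1-q}+O(|\zeta|^{-1-q-q_*})&&\text{for }\zeta\in\Omega,\ \Re\zeta\ge1.
\end{aligned}
\end{equation}
For $q=2$ take $a=1/8$.

We call a measurable function $m$ on $\R^2$ \emph{admissible} if $m(x,\cdot)=\eta*\nu_x$, where the $\nu_x$ are finite positive measures with the following property. For some positive measure $\nu\ne0$ and some finite $K$ we have $\nu\le\nu_x\le K\nu$ for all $x$, and $\nu_x=\nu$ for all large $|x|$. Given $0<\delta\le1/2$ and $r>0$, define
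\begin{gather*}
F_r(x,s)=\E\,m(x-rU,\,s-\delta|U|^q),\qquad b(s)=\E\,(\eta*\nu)(s-\delta|U|^q),\\
L_r(x)=\int_\R\log\frac{F_r(x,s)}{b(s)}\,\eta(s)\,ds.
\end{gather*}
The functions $m$ and $F_r$ inherit the ratio bound \eqref{eq:eta} in $s$. That bound also shows that $F_r/b-1$ is nonnegative and is dominated, uniformly in $s$, by a multiple of $\E[\jb{|U|^q}^2\one_{\{|x-rU|\le x_0\}}]$ for some $x_0$. This is a bounded integrable function of $x$, which justifies the integrations below.

Convolutions with $w$ and its truncations act in the variable $x$ only.

\begin{lemma}\label{lem:fact}
Let $0<\eps\le1/2$, and let $\delta$ be small enough in terms of $q$ and $\eps$. For each $0<r\le\delta$ there are $p\in[0,\eps]$ and a real function $k(y,t)$ on $\R^2$, even in $y$, such that
\begin{equation}\label{eq:k}
|k(y,t)|\le\eps e^{-a|y|}\jb t^{-14},\qquad\int_\R k(y,t)\,dy=0,
\end{equation}
and such that for every admissible $m$,
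\begin{equation}\label{eq:fact}
F_1=pF_r+(1-p)(w*F_r+k*F_r).
\end{equation}
\end{lemma}

\begin{proof}
Take $p=r^{1+q}$ if $q<2$ and $p=0$ if $q=2$, and put
\[
\Psi_r(\zeta)=\frac1{1-p}\Big(\frac{\varphi(\zeta)}{\varphi(r\zeta)}-p\Big),\qquad\zeta\in\Omega.
\]
Then $\Psi_r(0)=1$, and $\Psi_r\to\varphi$ locally uniformly as $r\to0$. We claim that
\begin{equation}\label{eq:Psi}
|\Psi_r(\zeta)|\lesssim\jb\zeta^{-q_*}\qquad(\zeta\in\Omega,\ r\le1/2).
\end{equation}
For $q=2$ this is clear, since $\Psi_r(\zeta)=e^{-(1-r^2)\zeta^2/4}$. Let $q<2$ and, by evenness, $\Re\zeta\ge0$. If $|r\zeta|<2$, both terms of $\Psi_r$ are $O(\jb\zeta^{-1-q})$. Otherwise $\Re(r\zeta)\ge1$, and the leading terms from \eqref{eq:Omega} cancel in $\varphi(\zeta)-p\varphi(r\zeta)$. This leaves $|\Psi_r(\zeta)|\lesssim r^{1+q}|r\zeta|^{-q_*}\le|\zeta|^{-q_*}$.

For complex $|\tau|\le3$ let $z_\tau=(1+i\delta\tau)^{-1/q}$. If $\delta$ is small, then $|z_\tau-1|\le a$. For $|\Im\xi|\le a$ and $\zeta=z_\tau\xi$ this gives $|\xi|\le1+2|\Re\zeta|$ and $|\Im\zeta|\le a+a|\xi|$, so $\zeta\in\Omega$. Hence
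\[
n(\xi,\tau)=\Psi_r(z_\tau\xi)-\varphi(\xi)
\]
is holomorphic on this set and is $O(\jb\xi^{-q_*})$. It tends to zero locally uniformly as $\delta\to0$, uniformly in $r\le\delta$. By Cauchy's estimates the same holds for each of its derivatives in $\tau$ on $[-2,2]$.

Fix a smooth even $\chi$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Define $k$ by $\widehat k(\xi,\tau)=n(\xi,\tau)\chi(\tau)$. The symmetries of $n$ make $k$ real and even in $y$. In the inversion formula, move $\xi$ to the line $\Im\xi=a\operatorname{sgn}y$ and integrate by parts up to $14$ times in $\tau$. Since $q_*>1$, we obtain the bound in \eqref{eq:k} for small $\delta$. The cancellation follows from $n(0,\tau)=0$.

Let $\sigma_r$ be the law of $(rU,\delta|U|^q)$, so that $F_r=m*\sigma_r$. For real $\xi$ and $|\tau|<3$,
\[
\widehat\sigma_r(\xi,\tau)=z_\tau\,\varphi(rz_\tau\xi),
\]
and likewise for $r=1$. For imaginary $\tau$ this is a change of variables, and the general case follows by analytic continuation. Therefore
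\[
\widehat\sigma_1=\big(p+(1-p)(\varphi(\xi)+\widehat k)\big)\widehat\sigma_r\qquad\text{for }\tau\in[-1,1].
\]
After multiplication by $\widehat\eta(\tau)$ this holds on all of $\R^2$, so it gives an identity between finite measures. Convolving that identity with $\nu_x(ds)\,dx$ yields \eqref{eq:fact}.
\end{proof}

Where $F_r$ varies rapidly we shall use a cruder substitute for \eqref{eq:fact}.

\begin{lemma}\label{lem:crude}
Let $0<\eps\le1/2$. There is a probability density $\widetilde w$ with $\widetilde w\ge w$ on $[-1,1]$ and $|\widetilde w-w|(y)\le\eps e^{-a|y|}$ that has the following property. If $\delta$ is small enough in terms of $q$ and $\eps$, and $r\le\delta$, then $\widetilde w*F_r\le(1+2\eps)F_1$ for every admissible $m$.
\end{lemma}

\begin{proof}
Let $\widetilde w$ be the normalized restriction of $w$ to $[-\ell,\ell]$. For large $\ell\ge1$ it has the first two properties, and $\widetilde w\le(1+\eps)w$. The ratio bound for $m$ gives
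\[
\widetilde w*F_r(x,s)\le\int_\R m(x-u,s-\delta|u|^q)J(u)\,du,
\]
where $J(u)=(1+\delta|u|^q)^2\,\E[\widetilde w(u-rU)(1+\delta|U|^q)^2]$. It suffices to show $J\le(1+2\eps)w$. On $[-2\ell,2\ell]$ we have $J\le(1+\eps)w+o(1)$ uniformly as $\delta\to0$, and $w$ is bounded below there. If $|u|>2\ell$, only the values $|U|\ge|u|/(2\delta)$ contribute. Thus $J(u)\lesssim(1+|u|^q)^2\exp(-\frac12|u/(2\delta)|^q)$, which gives $J(u)\le w(u)$ for small $\delta$.
\end{proof}

Next we show that the defect in Jensen's inequality controls oscillation. For a bounded measurable $h$ on $\R$ put
\begin{equation}\label{eq:HS}
H(x)=\log\Big(\frac12\int_{-1}^1e^{h(x+y)}dy\Big),\qquad S(x)=H(x)-\frac12\int_{-1}^1h(x+y)\,dy\ge0,
\end{equation}
and $S^*(x)=\sum_{j\in\Z}e^{-a|j|/2}S(x+j)$. For $K\ge1$ we call a point $x$ \emph{$K$-regular} if
\[
|H(x+j)-H(x)|\le a\jb j/4+\log K\qquad\text{for all }j\in\Z.
\]

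\begin{lemma}\label{lem:osc}
With this notation the following hold.
\begin{enumerate}
\item[(i)] $\int_\R\big(\theta(\Delta_yh)+\theta(\Delta_yH)\big)\,dx\lesssim\jb y^3\int_\R S$ for every $y$.
\item[(ii)] The set of points that are not $1$-regular has measure $\lesssim\int_\R S$.
\item[(iii)] If $x$ is $K$-regular and $g(y)=h(x-y)-H(x)$, then
\[
\int_\R e^{-a|y|}\Theta(g)\,dy\lesssim KS^*(x),\qquad\int_\R e^{-a|y|}|e^g-1|\,dy\lesssim K\min\big(1,S^*(x)^{1/2}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By definition,
\begin{equation}\label{eq:S}
\frac12\int_{-1}^1\Theta\big(h(x+y)-H(x)\big)\,dy=S(x).
\end{equation}
If $|x-x'|\le1$, the intervals of radius one about $x$ and $x'$ overlap in length at least one. Comparing $H(x)$ and $H(x')$ with $h$ on the overlap and using \eqref{eq:el1}, we get
\begin{equation}\label{eq:adj}
\theta\big(H(x)-H(x')\big)\lesssim S(x)+S(x').
\end{equation}
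This proves (i) for $H$ when $|y|\le1$. For $h$ and $|y|\le1$ use
\[
\theta(\Delta_yh(x))\le4\theta\big(h(x-y)-H(x+z)\big)+4\theta\big(h(x)-H(x+z)\big).
\]
Average over the $z$ with $|z|,|z+y|\le1$, integrate in $x$, and apply \eqref{eq:S}. For larger $y$, split the increment into $\lceil|y|\rceil$ steps and use \eqref{eq:el1}.

Put $S_j(x)=\sum_{|l|\le|j|}S(x+l)$. Since $|\alpha|\le a/8+8\theta(\alpha)/a$, inequality \eqref{eq:adj} gives
\[
|H(x+j)-H(x)|\le a|j|/8+CS_j(x).
\]
So a point that is not $1$-regular has $S_j(x)\ge c\jb j$ for some $j$. The Hardy--Littlewood inequality on each coset $x+\Z$, integrated over $x\in[0,1)$, proves (ii).

For (iii), on the interval $|y+j|\le1/2$ write
\[
g(y)=\big(h(x-y)-H(x+j)\big)+\big(H(x+j)-H(x)\big).
\]
By \eqref{eq:el1}, \eqref{eq:el2}, \eqref{eq:S} and \eqref{eq:adj}, the integrals of $\Theta(g)$ and $e^g$ over this interval are at most $CKe^{a|j|/4}\jb j^2S_j(x)$ and $CKe^{a|j|/4}$, respectively. Multiply by $e^{-a|j|}$ and sum over $j$. This gives the first estimate, as well as $\int e^{-a|y|}(1+e^g)\,dy\lesssim K$. The second estimate now follows from \eqref{eq:el2} and the Cauchy--Schwarz inequality.
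\end{proof}

We can now replace the signed factor in \eqref{eq:fact} by the positive operator
\[
Pv=pv+(1-p)\,w*v.
\]

\begin{proposition}\label{prop:step}
There is $\delta=\delta(q)\in(0,1/2]$ with the following property. For each $0<r\le\delta$ there is $p=p(r)\in[0,1/2]$ such that, for every admissible $m$ and every integrable $v:\R\to[0,1]$,
\begin{equation}\label{eq:step}
\int vL_1-\int(Pv)L_r\le2\int(L_1-L_r)+\frac14\big(\|v\|_2^2-\|Pv\|_2^2\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\eps>0$ be small, and take $\delta,p,k,\widetilde w$ from Lemmas~\ref{lem:fact} and~\ref{lem:crude}. No implicit constant below depends on $\eps$, $\delta$, $r$ or $m$. Write $F=F_r$ and $h=\log F$, and define $H,S,S^*$ by \eqref{eq:HS} for each fixed $s$. Put
\begin{gather*}
\mathcal S=\iint S(x,s)\eta(s)\,dx\,ds<\infty,\qquad D(x,s)=\int e^{-a|y|}\theta(\Delta_yh(x,s))\,dy,\\
G^\sharp(x,s)=G(x,s)+\int\jb t^{-4}G(x,s-t)\,dt\qquad\text{for }G\ge0.
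\end{gather*}
Call $(x,s)$ \emph{good} if $x$ is $1$-regular for $h(\cdot,s)$, and \emph{bad} otherwise. By Lemma~\ref{lem:osc}(i),(ii) and \eqref{eq:eta}, the function $R=(S^*+D)^\sharp+\one_{\mathrm{bad}}$ satisfies
\begin{equation}\label{eq:R}
\iint R\,\eta\,dx\,ds\lesssim\mathcal S.
\end{equation}
Let $\gamma_t(x,s)=e^{H(x,s-t)-H(x,s)}$, so that $\jb t^{-2}\le\gamma_t\le\jb t^2$, and set
\[
\Lambda(x,s)=\int\gamma_t(x,s)\int k(y,t)\,h(x-y,s-t)\,dy\,dt.
\]
We claim that, everywhere,
\begin{equation}\label{eq:point}
\log F_1-Ph\ge\tfrac12c_0S+(1-p)\Lambda-C\eps R,\qquad c_0=w(1).
\end{equation}
Both $w$ and $\widetilde w$ dominate $\frac{c_0}2\one_{[-1,1]}$. Splitting off this part and using the concavity of the logarithm gives
\begin{equation}\label{eq:jensen}
\log(w*F)\ge w*h+c_0S,\qquad\log(\widetilde w*F)\ge\widetilde w*h+c_0S.
\end{equation}

Suppose first that $(x,s)$ is bad. Lemma~\ref{lem:crude} and \eqref{eq:jensen} give $\log F_1\ge\widetilde w*h+c_0S-2\eps$. Since $|\alpha|\le1+\theta(\alpha)$ and $p\le\eps$,
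\[
|\widetilde w*h-Ph|=\Big|\int\big(\widetilde w-(1-p)w\big)(y)\,\Delta_yh\,dy\Big|\lesssim\eps(1+D).
\]
In the same way \eqref{eq:k} gives $|\Lambda|\lesssim\eps(1+D^\sharp)$. This proves \eqref{eq:point} at bad points.

Now let $(x,s)$ be good. Then $x$ is $\jb t^4$-regular for $h(\cdot,s-t)$. Put $g_t(y)=h(x-y,s-t)-H(x,s-t)$ and
\begin{align*}
X&=e^{-H}\,k*F=\int\gamma_t\int k(y,t)\big(e^{g_t(y)}-1\big)\,dy\,dt,\\
Y&=e^{-H}\,w*F=1+\int w(y)\big(e^{g_0(y)}-1\big)\,dy .
\end{align*}
Replacing $e^{g_t}-1$ by $g_t$ in $X$ produces $\Lambda$. Hence Lemma~\ref{lem:osc}(iii), \eqref{eq:k} and the Cauchy--Schwarz inequality in $t$ yield
\[
|X|\lesssim\eps,\qquad X^2\lesssim\eps^2R,\qquad|X-\Lambda|\lesssim\eps R,\qquad(Y-1)^2\lesssim R.
\]
Moreover $Y\ge c_0$. For small $\eps$ we thus have $|X|\le Y/2$, and
\[
\log(Y+X)\ge\log Y+X-C|X||Y-1|-CX^2\ge\log Y+\Lambda-C\eps R.
\]
By \eqref{eq:fact} and concavity, $\log F_1\ge ph+(1-p)(H+\log(Y+X))$. Since $H+\log Y=\log(w*F)$, inequality \eqref{eq:jensen} completes the proof of \eqref{eq:point}.

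The term $\Lambda$ is linear in the oscillation of $h$, but it becomes quadratic after integration. Let $u$ be either $1$ or $1-v$. As $k(\cdot,t)$ is even and has mean zero,
\[
\int u\Lambda\,dx=-\frac12\iiint k(y,t)\,\Delta_y(u\gamma_t)(x,s)\,\Delta_yh(x,s-t)\,dx\,dy\,dt.
\]
The bound $\gamma_t\le\jb t^2$ gives
\[
|\Delta_y(u\gamma_t)|\le\jb t^2\Big(|\Delta_yu|+\min\big(1,|\Delta_yH(x,s)|\big)+\min\big(1,|\Delta_yH(x,s-t)|\big)\Big).
\]
Apply the last inequality in \eqref{eq:el1}, then \eqref{eq:k}, Lemma~\ref{lem:osc}(i) and \eqref{eq:eta}. We obtain
\[
\Big|\iint u\Lambda\,\eta\,dx\,ds\Big|\lesssim\eps\big(\mathcal S+\mathcal E(u)\big),\qquad\mathcal E(u)=\iint e^{-a|y|}|\Delta_yu|^2\,dx\,dy.
\]
Multiplying \eqref{eq:point} by $u(x)\eta(s)$, integrating, and using \eqref{eq:R}, we arrive at
\[
\int u\,(L_1-PL_r)\ge\frac{c_0}2\iint uS\eta\,dx\,ds-C\eps\big(\mathcal S+\mathcal E(u)\big).
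\]
For $u=1$ and small $\eps$ this gives $\int(L_1-L_r)\ge c_0\mathcal S/4$. For $u=1-v$ it then gives
\[
\int v\,(L_1-PL_r)\le(1+C\eps)\int(L_1-L_r)+C\eps\,\mathcal E(v).
\]
By Plancherel's theorem and \eqref{eq:real},
\[
\mathcal E(v)\lesssim\int\min(1,\xi^2)|\widehat v(\xi)|^2d\xi\lesssim\|v\|_2^2-\|Pv\|_2^2.
\]
Since $P$ is self-adjoint, \eqref{eq:step} follows once $\eps$ is small enough in terms of $q$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Fix $\delta=\delta(q)$ from Proposition~\ref{prop:step}. A $\rho$-lacunary set splits into at most $1+\log(1/\delta)/\log\rho$ sets that are $\delta^{-1}$-lacunary. By monotone convergence it suffices to treat finitely many radii $t_0<\dots<t_N$ with $t_{k-1}\le\delta t_k$, and a bounded, compactly supported $f\ge0$.

For $\mathbf r\in(0,\infty)^d$ define
\[
K_{\mathbf r}(x,s)=\eta\Big(s+\frac{\delta d}q-\delta\sum_{i=1}^d\Big|\frac{x_i}{r_i}\Big|^q\Big)\prod_{i=1}^dw_{r_i}(x_i).
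\]
The integral $b(s)=\int K_{\mathbf r}(x,s)\,dx$ does not depend on $\mathbf r$. Put
\[
L_{\mathbf r}(x)=\int_\R\log\Big(1+\frac{(f*K_{\mathbf r}(\cdot,s))(x)}{b(s)}\Big)\eta(s)\,ds,\qquad\mathcal L_k=L_{(t_k,\dots,t_k)}.
\]
Then $L_{\mathbf r}\ge0$ and $\int L_{\mathbf r}\le\|f\|_1$. These functions detect the level sets of the ball averages.

\begin{lemma}\label{lem:ball}
There is $\lambda_q>0$ such that $A_{t_k}f(x)>\lambda_q$ implies $\mathcal L_k(x)\ge1$.
\end{lemma}

\begin{proof}
Under the density $\prod w(x_i)$, the variable $|x|_q^q$ has the gamma distribution with parameter $d/q$. For $d\ge4$ its density is $O(d^{-1/2})$ by Stirling's formula, so $b(s)\lesssim d^{-1/2}$. For $d\le3$ the same bound holds because $\eta$ is bounded.

Let $x\in B$, $|s|\le1$, and $\sigma=d/q-|x|_q^q\ge0$. By \eqref{eq:eta},
\[
K_{(1,\dots,1)}(x,s)\ge\frac{\eta(0)e^\sigma}{(2+\sigma)^2}\,c_q^de^{-d/q}\gtrsim c_q^de^{-d/q}=\frac{(d/q)^{d/q}e^{-d/q}}{\Gamma(1+d/q)\,|B|}\gtrsim\frac1{\sqrt d\,|B|}.
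\]
After scaling we get $\mathcal L_k\ge c\log(1+cA_{t_k}f)$.
\end{proof}

For $1\le k\le N$ let $p_k=p(t_{k-1}/t_k)$. Let $P_{k,i}$ be the operator $v\mapsto p_kv+(1-p_k)w_{t_k}*v$ acting in the $i$-th variable, and put $P_k=P_{k,1}\cdots P_{k,d}$. The operator $P_k$ is convolution with a symmetric probability measure.

\begin{lemma}\label{lem:tensor}
Let $v:\R^d\to[0,1]$ be integrable and put $\mathcal D_k(v)=\|v\|_2^2-\|P_kv\|_2^2$. Then
\begin{gather}
\int v\mathcal L_k-\int(P_kv)\mathcal L_{k-1}\le2\int(\mathcal L_k-\mathcal L_{k-1})+\frac14\mathcal D_k(v),\label{eq:tensor}\\
\|v-P_1\cdots P_kv\|_2^2\lesssim\mathcal D_k(v).\label{eq:square}
\end{gather}
\end{lemma}

\begin{proof}
Let $L^{(i)}=L_{\mathbf r}$, where the first $i$ entries of $\mathbf r$ equal $t_k$ and the others equal $t_{k-1}$. Put $v^{(d)}=v$ and $v^{(i-1)}=P_{k,i}v^{(i)}$. Fix $i$ and the variables $x'=(x_j)_{j\ne i}$, and consider
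\[
m(y,s)=\int_{\R^{d-1}}\big(1+f(t_ky,x'-u)\big)\,\eta\Big(s+\frac{\delta d}q-\delta\sum_{j\ne i}\Big|\frac{u_j}{r_j}\Big|^q\Big)\prod_{j\ne i}w_{r_j}(u_j)\,du,
\]
where the $i$-th argument of $f$ is written first. This function is admissible. Its associated functions $L_1(y)$ and $L_r(y)$, with $r=t_{k-1}/t_k$, are $L^{(i)}(t_ky,x')$ and $L^{(i-1)}(t_ky,x')$. Apply Proposition~\ref{prop:step} and integrate in $x'$ to get
\[
\int v^{(i)}L^{(i)}-\int v^{(i-1)}L^{(i-1)}\le2\int\big(L^{(i)}-L^{(i-1)}\big)+\frac14\big(\|v^{(i)}\|_2^2-\|v^{(i-1)}\|_2^2\big).
\]
Summing over $i$ gives \eqref{eq:tensor}.

The symbol of $P_k$ is $\pi_k(\xi)=\prod_i\big(p_k+(1-p_k)\varphi(t_k\xi_i)\big)\in(0,1]$. Put $Q=\sum_i\min(1,t_k^2\xi_i^2)$. By \eqref{eq:real} we have $\pi_k\le e^{-cQ}$, so $1-\pi_k^2\gtrsim\min(1,Q)$. On the other hand, lacunarity gives
\[
0\le1-\pi_1\cdots\pi_k\le\sum_i\min\Big(1,\,C\sum_{j\le k}t_j^2\xi_i^2\Big)\lesssim Q,
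\]
and $1-\pi_1\cdots\pi_k\le1$. Now \eqref{eq:square} follows from Plancherel's theorem.
\end{proof}

We are ready to estimate the union of the sets $E_k=\{\mathcal L_k\ge1\}$, each of which has finite measure. Define backwards
\[
v_N=\one_{E_N},\qquad v_{k-1}=\max(\one_{E_{k-1}},P_kv_k).
\]
These are the usual hitting probabilities for the random walk with steps $P_k$, and $0\le v_k\le1$. Put $g_N=v_N$ and $g_k=v_k-P_{k+1}v_{k+1}$ for $k<N$. Each $g_k$ is nonnegative and vanishes off $E_k$, and
\[
I:=\int v_0=\sum_{k=0}^N\int g_k.
\]
Since $v_k^2-(P_{k+1}v_{k+1})^2\le2g_k$, we have
\begin{equation}\label{eq:energy}
\sum_{k=1}^N\mathcal D_k(v_k)\le\|v_N\|_2^2+\sum_{k=0}^{N-1}\big(\|v_k\|_2^2-\|P_{k+1}v_{k+1}\|_2^2\big)\le2I.
\end{equation}
Using $\mathcal L_k\ge1$ on $E_k$, and then \eqref{eq:tensor} and \eqref{eq:energy}, we find
\[
I\le\sum_{k=0}^N\int g_k\mathcal L_k=\int v_0\mathcal L_0+\sum_{k=1}^N\Big(\int v_k\mathcal L_k-\int(P_kv_k)\mathcal L_{k-1}\Big)\le2\int\mathcal L_N+\frac I2.
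\]
Thus $I\le4\|f\|_1$.

By construction $P_1\cdots P_kv_k\le v_0$, while $v_k=1$ on $E_k$. So at each point of $\bigcup_kE_k$, either $v_0\ge1/2$ or $v_k-P_1\cdots P_kv_k\ge1/2$ for some $k\ge1$. Lemma~\ref{lem:ball}, \eqref{eq:square} and \eqref{eq:energy} now give
\[
\big|\{\max_kA_{t_k}f>\lambda_q\}\big|\le2I+4\sum_{k=1}^N\|v_k-P_1\cdots P_kv_k\|_2^2\lesssim I\lesssim\|f\|_1.
\]
Applying this to multiples of $f$ proves Theorem~\ref{thm:main}.\qed

\section{Proof of Theorem \ref{thm:lower}}

Let $2<q<\infty$. We first show that no nontrivial dilation maps the zeros of $\varphi$ into themselves.

\begin{lemma}\label{lem:zeros}
For each positive $\vartheta\ne1$ there is $\zeta>0$ with $\varphi(\zeta)=0$ and $\varphi(\vartheta\zeta)\ne0$.
\end{lemma}

\begin{proof}
If $\varphi\ge0$ on $\R$, then $e^{-|u|^q}=1-o(u^2)$ would be a nonconstant characteristic function with zero variance. So $\varphi$ has a positive zero. For $\vartheta<1$ take the smallest one. If $\vartheta>1$ and $q$ is not an even integer, then $\kappa_q\ne0$ in Lemma~\ref{lem:asymp}, and we take the largest one.

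It remains to treat $\vartheta>1$ and even $q\ge4$. We use a saddle point expansion; see \cite{Se} for a detailed study of these zeros. With $g(z)=z^q-iqz$,
\[
\varphi(qT^{1-1/q})=c_qT^{1/q}\int_\R e^{-Tg(z)}dz,\qquad T>0.
\]
Let $\psi_0=\pi/(2q-2)$ and $z_0=e^{i\psi_0}$, so that $g'(z_0)=0$. Move the contour to the line $\Im z=\sin\psi_0$. On it $\Re g-\Re z^q$ is constant, and $\Re z^q\to\infty$ at both ends. The critical points of $\Re z^q$ along the line are those where $\psi=\arg z$ is an odd multiple of $\psi_0$. At such points $|\Re z^q|=\sin^q\psi_0\,\sin^{1-q}\psi$. This is largest exactly at $z_0$ and $-\bar z_0$, where $\Re z^q<0$. So these are the only global minima of $\Re g$ on the line. Also $\Re g''(z_0)=q(q-1)\sin\psi_0>0$.

Since $g(-\bar z)=\overline{g(z)}$, the integral is twice the real part of the integral over the right half of the line. By Laplace's method \cite[Chapter 4]{Ol} the latter equals
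\[
e^{-Tg(z_0)}\Big(\frac{2\pi}{Tg_2}\Big)^{1/2}\Big(1+\frac{c_1}T+O(T^{-2})\Big),\qquad
c_1=\frac{5g_3^2}{24g_2^3}-\frac{g_4}{8g_2^2}=\frac{(q-2)(2q-1)}{24q(q-1)\,iz_0},
\]
where $g_j=g^{(j)}(z_0)$. Here $g(z_0)=-(q-1)iz_0$ and $\Im c_1\ne0$. For large $T$, therefore, $\varphi(qT^{1-1/q})$ is a positive multiple of $\sin\Phi(T)$, where $\Phi$ is continuous and
\[
\Phi(T)=\alpha_1T+\alpha_0+\alpha_{-1}T^{-1}+O(T^{-2}),\qquad\alpha_1>0,\quad\alpha_{-1}\ne0.
\]
For large integers $j$ choose $T_j$ with $\Phi(T_j)=\pi j$, and put $\mu=\vartheta^{q/(q-1)}>1$. If the lemma failed, we would have $\Phi(\mu T_j)=\pi n_j$ with $n_j\in\Z$. Then, as $j\to\infty$,
\[
\pi(n_j-\mu j)=(1-\mu)\alpha_0+(\mu^{-1}-\mu)\alpha_{-1}T_j^{-1}+O(T_j^{-2}).
\]
So $n_j-\mu j$ converges without being eventually constant. Convergence gives $n_{j+1}-n_j\to\mu$, hence $\mu\in\Z$. But then $n_j-\mu j$ is a sequence of integers, a contradiction.
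\end{proof}

Fix distinct $t_1,\dots,t_N\in\T$. For $j\ne k$ choose $\zeta_{jk}$ with $\varphi(\zeta_{jk})=0$ and $\varphi(t_j\zeta_{jk}/t_k)\ne0$. The vectors $\xi^j=(\zeta_{jk}/t_k)_{k\ne j}\in\R^{N-1}$ then satisfy
\begin{equation}\label{eq:diag}
\prod_i\varphi(t_k\xi^j_i)=0\quad(k\ne j),\qquad a_j:=\prod_i\varphi(t_j\xi^j_i)\ne0.
\end{equation}
Let $Z$ be a standard normal variable and define $\beta>0$ by $\PP(Z>\beta)=1/N$. Take $n$ so large that $\beta\sqrt{2/n}<\min_j|a_j|$, and let $d\ge d_0=N(N-1)n$. Place $n$ copies of each $\xi^j$ on disjoint blocks of the first $d_0$ coordinates. Call the resulting vectors $\xi^{jl}\in\R^d$, $1\le l\le n$. With independent phases $\omega_{jl}$, uniform on $[0,2\pi)$, put
\[
G_\omega(x)=\prod_{j=1}^N\prod_{l=1}^n\Big(1+\frac\beta{a_j}\sqrt{\frac2n}\,\cos(\omega_{jl}+\xi^{jl}\cdot x)\Big).
\]
This random function is nonnegative and stationary in $x$, and has mean one.

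We transfer the weak type inequality to $G_\omega$ as in \cite{Cal}. Choose $R_0$ with $t_kB\subset[-R_0,R_0]^d$ for all $k$. Apply \eqref{eq:weak} to the restriction of $G_\omega$ to $[-R-R_0,R+R_0]^d$, take expectations, divide by $(2R)^d$, and let $R\to\infty$. This gives
\begin{equation}\label{eq:transfer}
C(q,d,\T)\ge\lambda\,\PP\big(\max_kA_{t_k}G_\omega(0)>\lambda\big).
\end{equation}

The first $d_0$ coordinates of a uniform point of $B$ have density proportional to $(1-q|y|_q^q/d)_+^{(d-d_0)/q}$. As $d\to\infty$, this density converges to $\prod_iw(y_i)$ in $L^1(\R^{d_0})$. The blocks are disjoint, so \eqref{eq:diag} shows that for every $\omega$,
\[
A_{t_k}G_\omega(0)\longrightarrow W_{k,n}:=\prod_{l=1}^n\Big(1+\beta\sqrt{\frac2n}\,\cos\omega_{kl}\Big).
\]
The variables $W_{1,n},\dots,W_{N,n}$ are independent. By the central limit theorem and the law of large numbers, $\log W_{k,n}$ converges in distribution to $\beta Z-\beta^2/2$. Take $\lambda=e^{\beta^2/2}$ in \eqref{eq:transfer}, and let first $d\to\infty$ and then $n\to\infty$. We obtain
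\[
\liminf_{d\to\infty}C(q,d,\T)\ge e^{\beta^2/2}\big(1-(1-1/N)^N\big)\ge\tfrac12e^{\beta^2/2}.
\]
Finally, the Gaussian tail bounds $c(1+\beta)^{-1}e^{-\beta^2/2}\le1/N\le e^{-\beta^2/2}$ hold with an absolute constant $c$. They give $e^{\beta^2/2}\ge cN/(1+\sqrt{2\log N})$, and Theorem~\ref{thm:lower} follows.\qed

\end{document}
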